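\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lie}{\mathrm{Lie}}

\title{Uniform openness of Galois images\\
for certain abelian varieties of Picard type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

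\begin{abstract}
We prove Cadoret's uniform open image conjecture for the rational points of
every Picard modular surface of positive irregularity, at every odd prime
not dividing the discriminant or the level.
No condition is imposed on the reduction of the abelian varieties.
We also obtain cases of the conjecture over ball quotients of arbitrarily
large dimension.
\end{abstract}

\section{Introduction}

Let $K\subset\C$ be a number field, $S$ a smooth geometrically connected
quasi-projective variety over $K$ and $\cA\to S$ an abelian scheme.
For a prime $\ell$, let $T_\ell$ be the $\ell$-adic Tate module of a
geometric fiber, and let $\Pi$ and $\bar\Pi$ be the images of $\pi_1(S)$
and $\pi_1(S_{\bar K})$ in $GL(T_\ell)$.
A point $s\in S(K)$ gives, up to conjugation, a homomorphism
$\rho_s\colon G_K\to\Pi$, which is the Galois representation attached to
the fiber $\cA_s$. We write $\Pi_s$ for its image.
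For rational points and Tate modules, the uniform open image conjecture
reads as follows.

\begin{conjecture}[cf.\ \cite{Ca}]\label{UOI}
There is an integer $B$ such that the set
$\{s\in S(K)\mid [\Pi:\Pi_s]>B\}$ is not Zariski dense in $S$.
\end{conjecture}

\noindent
When $S$ is a curve, this is a theorem of Cadoret and Tamagawa
(\cite{CT1}, \cite{CT2}), which extends Manin's bound \cite{Ma} for the
$\ell$-primary torsion of elliptic curves.
In higher dimension the conjecture is open.
The work closest to ours is that of Dimitrov and Ramakrishnan \cite{DR2}.
For a double cover of certain Picard modular surfaces and for inert $\ell$,
they bound the integers $r$ for which $\Pi_s$ modulo $\ell^r$ lies in a Borel
subgroup. We treat all the ways in which $\Pi_s$ can be small,
and we allow split primes as well.

Let $F$ be an imaginary quadratic field and $\cO$ its ring of integers.
Our first condition on $\cA$ is the following.

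\vspace{1mm}

(Pic) $\cA$ is polarized, has relative dimension $g\ge3$, and carries an
action of $\cO$ over $S$ on which the Rosati involution is complex
conjugation. The resulting hermitian form $h$ on the homology
$V=H_1(\cA_{s_0}(\C),\Q)$ of a complex fiber has signature $(g-1,1)$.

\vspace{1mm}

\noindent
Put $G=U(V)$, and let $\B$ be the associated complex ball, of dimension $g-1$.
For a compact open subgroup $L$ of $G(\A_f)$, let $q(L)$ be the irregularity
of $(G(\Q)\cap L)\backslash\B$.
By the irregularity of a variety we always mean the dimension of the space of
holomorphic $1$-forms on a smooth projective model.
We consider two further conditions.

\vspace{1mm}

(Irr) The image of $\pi_1(S(\C),s_0)$ in $G(\Q)$ lies in a compact open
subgroup $L\subset G(\A_f)$ with $q(L)>0$.

\vspace{1mm}

(Dom) The period map from the universal cover of $S(\C)$ to $\B$ is
submersive at some point.

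\vspace{1mm}

\noindent
The group $L$ need not be neat.
We call $\ell$ {\it good} if it is odd and unramified in $F$, and
$L=L^\ell L_\ell$, where $L^\ell\subset G(\A_f^\ell)$ and $L_\ell$ is the
stabilizer of a self-dual lattice in $V_\ell=V\otimes\Q_\ell$.
All but finitely many primes are good. Our main result is

\begin{theorem}\label{main}
Suppose that $g=3$, that {\rm (Pic)} and {\rm (Irr)} hold, and that $\ell$ is
good. Then Conjecture \ref{UOI} is true. Moreover, the groups $\Pi_s$ for
$s\in S(K)$ form finitely many conjugacy classes in $\Pi$.
\end{theorem}

\noindent
In higher dimension we prove

\begin{theorem}\label{high}
Suppose that {\rm (Pic)}, {\rm (Irr)} and {\rm (Dom)} hold.

\noindent
$(1)$ If $g$ is prime, then Conjecture \ref{UOI} is true for every good
$\ell$ which splits in $F$. Furthermore, for every prime $\ell$, the points
$s\in S(K)$ with $[\Pi:\Pi_s]=\infty$ are not Zariski dense.

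\noindent
$(2)$ For any $g$ and any good $\ell$, there is an integer $r$ such that the
points $s\in S(K)$ for which $\cA_s$ has a $G_K$-stable cyclic subgroup of
order $\ell^r$ are not Zariski dense.
\end{theorem}

\noindent
As in \cite{DR1} and \cite{DR2}, we apply a theorem of Faltings to covers
whose irregularity exceeds their dimension.
The new step is to show that a single $1$-form produces infinitely many
independent $1$-forms invariant under a closed subgroup of $L_\ell$, as soon as
the Lie algebra of that subgroup satisfies a simple condition.
For $g=3$, the non-open subgroups which may fail this condition stabilize a
line. We deal with them by raising the character of that line to a fixed
power, which removes its ramification away from $\ell$.

Let $F$ have discriminant $-D$ with $D\equiv3 \bmod 8$ and $D>3$, and let
$K\supset F$. To a principally polarized abelian threefold $A$ over $K$
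satisfying (Pic), \cite{DR2} attaches a character
$\e_{A,D}\colon G_K\to\{\pm1\}$. It is the product, over $p\mid D$, of the
characters
$G_K\to PGL_2(\mathbb{F}_p)/PSL_2(\mathbb{F}_p)$ given by the projective action
on the three-dimensional quadratic space $A[\mathfrak p]$, where
$\mathfrak p^2=p\cO$. We obtain

\begin{corollary}\label{cor}
Let $\ell\nmid 2D$. As $A$ runs over the threefolds above with $\e_{A,D}=1$,
the images of $G_K$ in $GL(T_\ell A)\simeq GL_6(\Z_\ell)$ form finitely many
conjugacy classes.
\end{corollary}

\noindent
By Bogomolov's theorem \cite{Bg}, each of these images is open in the
$\Z_\ell$-points of its Zariski closure, so the index is bounded
independently of $A$.

Conjecture \ref{UOI} remains open in general. Our method says nothing about
ball quotients of irregularity zero, and we do not treat points of bounded
degree.

Section 2 constructs the $1$-forms. Section 3 collects the known results on
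Conjecture \ref{UOI} that we use and introduces limits of Galois images.
The proofs are completed in Section 4.

\section{Oscillator representations}

In this section $(V,h)$ is a hermitian space over $F$ of signature
$(g-1,1)$, with $g\ge3$.

\subsection{Basic notions}

We identify the center of $G$ with the torus of elements of norm one in $F$,
and write $F^1$, $F_p^1$ and $\A^1_f$ for its points over $\Q$, $\Q_p$ and
$\A_f$. Let $Z_p$ be the maximal compact subgroup of $F_p^1$. Thus $Z_p=F_p^1$
unless $p$ splits, and $F^1\cap\prod_pZ_p=\cO^\times$. Put
\[
Y_L=G(\Q)\backslash(\B\times G(\A_f)/L),\qquad
\cH=\varinjlim_L H^1(\bar Y_L,\C),
\]
where $\bar Y_L$ is a smooth projective model of $Y_L$.
Holomorphic $1$-forms invariant under a finite group descend to a smooth model
of the quotient. Hence $\cH^L=H^1(\bar Y_L,\C)$, whether or not $L$ is neat.
The determinant identifies $\pi_0(Y_L)$ with $F^1\backslash\A_f^1/\det L$,
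and the neutral component is $(G(\Q)\cap L)\backslash\B$.

Let $\mu$ be a unitary Hecke character of $F$ whose restriction to the ideles
of $\Q$ is the quadratic character of $F/\Q$, and let $\e\in F^\times$ have
trace zero. For each $p$, the symplectic form
\[
\langle x,y\rangle=\mathrm{Tr}_{F/\Q}(\e h(x,y)),
\]
the standard character $\psi$ of $\Q_p/\Z_p$ and the splitting given by $\mu$
define a Weil representation $\omega_p$ of $G(\Q_p)$. It depends on $\e$ only
modulo local norms. For a character $\chi$ of $F^1\backslash\A_f^1$, let
$\omega_p(\chi)$ be the largest quotient of $\omega_p$ with central character
$\chi_p$, and put $\omega(\mu,\e,\chi)=\bigotimes'_p\omega_p(\chi)$.
This is an irreducible representation of $G(\A_f)$.
If $p$ splits, then $G(\Q_p)\simeq GL_g(\Q_p)$ and
\begin{equation}\label{ind}
\omega_p(\chi)\simeq
\mathrm{Ind}\bigl((\nu_p\circ\det\nolimits_{g-1})\otimes\chi_p\nu_p^{1-g}\bigr).
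\end{equation}
Here the induction is the unitary one from the parabolic subgroup of type
$(g-1,1)$, and the character $\nu_p$ depends only on $\mu$
(\cite{Li}, Appendix D).

\begin{theorem}[\cite{Li}, Proposition 4.13; cf.\ \cite{GR} for $g=3$]
\label{Liu}
There is a set $\mathcal{P}$ of pairs $(\mu,\e)$ such that
\[
\cH\simeq\bigoplus_{(\mu,\e)\in\mathcal{P}}\ \bigoplus_{\chi}\
\omega(\mu,\e,\chi),
\]
where $\chi$ runs over all characters of $F^1\backslash\A_f^1$.
\end{theorem}

\noindent
The set $\mathcal P$ is described explicitly in \cite{Li}. We only need the
fact that there is no condition on $\chi$.

Fix $L$ and a good prime $\ell$, and let $\Lambda$ be the self-dual lattice
stabilized by $L_\ell$. We define a space of functions $\Omega$, on which
$L_\ell$ acts by $(\gamma f)(y)=f(\gamma^{-1}y)$.

If $\ell$ is inert, let $\delta\in F_\ell$ be a unit of trace zero, and use the
symplectic form $\langle x,y\rangle=\mathrm{Tr}(\delta h(x,y))$.
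Let $\Omega$ consist of the compactly supported functions
$f\colon V_\ell\to\C$ such that
\[
f(y+a)=\psi(\tfrac12\langle y,a\rangle)f(y)\qquad(y\in V_\ell,\ a\in\Lambda).
\]
If $\ell$ splits, write $V_\ell=W\oplus W^\vee$ for the decomposition given by
the two primes above $\ell$. We order them so that the parabolic subgroup in
\eqref{ind} stabilizes a line of $W$. Let $\Omega$ consist of the locally
constant functions on the set of primitive vectors of $\Lambda\cap W$.

In both cases, $\Omega$ is the direct sum of its eigenspaces $\Omega[\alpha]$
for the characters $\alpha$ of $Z_\ell$.

\begin{lemma}\label{local}
Suppose that $\omega_\ell(\chi)$ has a non-zero $L_\ell$-fixed vector. Then
$\chi$ is trivial on $Z_\ell$, and for every $\chi'$ we have
$\omega_\ell(\chi')\simeq\Omega[\chi'|_{Z_\ell}]$ as representations of
$L_\ell$.
\end{lemma}

\begin{proof}
If $\ell$ splits, the characters in \eqref{ind} must be unramified, and the
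assertion follows from the Iwasawa decomposition.

Let $\ell$ be inert. Then $\omega_\ell(\chi')$ is the $\chi'_\ell$-eigenspace
of $\omega_\ell$. So $\omega_\ell$ contains an $L_\ell$-fixed vector
$\phi\neq0$. We may assume that $\e=\ell^j\delta$ with $j\in\{0,1\}$.
Choose isotropic vectors $e,e'\in\Lambda$ with $h(e,e')=1$.
In the mixed model attached to $F_\ell e$, vectors of $\omega_\ell$ are
vector-valued functions of $\xi\in F_\ell$. Up to signs in the exponents, the
transvection $x\mapsto x+c\delta h(x,e)e$ $(c\in\Z_\ell)$ acts as
multiplication by $\psi(\ell^j\delta^2c\,\xi\bar\xi)$, and the element $ae$
$(a\in F_\ell)$ of the Heisenberg group acts as multiplication by
$\psi(\mathrm{Tr}(\ell^j\delta a\bar\xi))$.

Since $\xi\bar\xi$ has even valuation, $\phi$ is supported on $\cO_\ell$.
Therefore $\phi$ is fixed by the subgroup $\ell^{-j}\cO_\ell e$ of the
Heisenberg group, and likewise by $\ell^{-j}\cO_\ell e'$.
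The commutators of these two groups act by the scalars
$\psi(\ell^{-j}\Z_\ell)$, so $j=0$.

Now we may use the lattice model (\cite{MVW}, Chapter 2). It identifies
$\omega_\ell|_{L_\ell}$ with the twist of $\Omega$ by a character of $L_\ell$.
The orbit $L_\ell e$ spans $\Lambda$, so $\phi$ is fixed by the subgroup
$\Lambda$ of the Heisenberg group. Hence $\phi$ is a multiple of the
characteristic function of $\Lambda$. As this function is fixed by $L_\ell$ in
$\Omega$, the twisting character is trivial. Finally $\chi$ is trivial on
$Z_\ell$ because $Z_\ell\subset L_\ell$.
\end{proof}

\begin{proposition}\label{global}
Suppose that $\cH^L\ne0$ and that $\ell$ is good. Then, for every open subgroup
$J\subset L_\ell$ containing the scalars $\cO^\times$, we have
\[
2q(L^\ell J)\ge\dim\Omega^J .
\]
In particular, $\cH^L\neq0$ is equivalent to $q(L)>0$.
\end{proposition}

\begin{proof}
Choose a summand $\pi=\omega(\mu,\e,\chi)$ of $\cH$ with $\pi^L\ne0$.
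Let $\alpha$ be a character of $Z_\ell/\cO^\times$. The group
$(\prod_pZ_p)/\cO^\times$ is an open subgroup of $F^1\backslash\A_f^1$.
Hence there is a character $\eta_\alpha$ of $F^1\backslash\A_f^1$ which equals
$\alpha$ on $Z_\ell$ and is trivial on $Z_p$ for all $p\ne\ell$.
By Theorem \ref{Liu}, $\pi_\alpha=\omega(\mu,\e,\chi\eta_\alpha)$ is a summand
of $\cH$.

Let $p\ne\ell$. If $p$ does not split, then $\pi_\alpha$ and $\pi$ have the
same component at $p$. If $p$ splits, then \eqref{ind} shows that their
components have isomorphic restrictions to any maximal compact subgroup.
Thus the prime-to-$\ell$ part of $\pi_\alpha$ has a non-zero $L^\ell$-fixed
vector. By Lemma \ref{local}, the subspace
\[
M=\bigoplus_\alpha\pi_\alpha^{L^\ell J}\subset H^1(\bar Y_{L^\ell J},\C)
\]
has dimension at least $\sum_\alpha\dim\Omega[\alpha]^J=\dim\Omega^J$.

It remains to show that restriction to the neutral component is injective on
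$M$. Let $\xi\ne1$ be a character of the finite group
$C=\pi_0(Y_{L^\ell J})$. We claim that $\pi_\alpha\otimes(\xi\circ\det)$ is not
isomorphic to any $\pi_\beta$. Since $g-1\ge2$, the unitary characters in
\eqref{ind} are determined by the induced representation. An isomorphism would
therefore force $\xi_p=1$ for all split $p$. The Hecke character
$z\mapsto\xi(z/\bar z)$ of $F$ would then be trivial at a set of primes of
density one, and so $\xi=1$. This proves the claim.

If $m\in M$ vanishes on the neutral component, then $\sum_\xi\xi\cdot m=0$,
where $\xi$ runs over all characters of $C$, regarded as locally constant
functions. Project this relation to the sum of the isotypic components of the
$\pi_\alpha$. By the claim, we obtain $m=0$.
\end{proof}

\subsection{Invariants of certain closed subgroups}

We keep the good prime $\ell$. If $\ell$ splits, we identify $\su(V_\ell)$ with
$\mathfrak{sl}(W)$.

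\begin{definition}
A $\Q_\ell$-subalgebra $\fh\subset\su(V_\ell)$ is {\it small} if one of the
following holds:

\noindent
(1) $\ell$ is inert, and some non-zero $x\in V_\ell$ satisfies $h(Xx,x)=0$ for
all $X\in\fh$.

\noindent
(2) $\ell$ splits, and some non-zero $x\in W$ satisfies $\fh x\ne W$.
\end{definition}

\noindent
Condition (1) says that the moment map of $\fh$ has a non-trivial zero. That
such zeros should give invariant vectors is a familiar principle of geometric
quantization. In our situation it is easy to verify directly.

\begin{theorem}\label{forms}
Suppose that $q(L)>0$. Let $H\subset L_\ell$ be a closed subgroup whose Lie
algebra $\fh$ is a small subalgebra of $\su(V_\ell)$. Then $q(L^\ell J)$ is
unbounded as $J$ runs over the open subgroups of $L_\ell$ containing $H$.
\end{theorem}

\begin{proof}
We may replace $H$ by $\cO^\times H$. Every vector of $\Omega$ has an open
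stabilizer. So, by Proposition \ref{global}, it suffices to show that
$\Omega^H$ has infinite dimension. Take $x$ as in the definition, scaled to be
primitive in $\Lambda$.

Let $\ell$ be split. The orbit $Hx$ is closed but not open in $W$. The sets
$Hx+\ell^k(\Lambda\cap W)$, $k\ge1$, are open, closed and $H$-stable, and they
decrease to $Hx$. Infinitely many of them are therefore distinct, and the
characteristic functions of these are linearly independent.

Let $\ell$ be inert. Let $\mathfrak m$ be a linear complement in $\fh$ to the
Lie algebra of the stabilizer $H_x$. The orbit map $H/H_x\to V_\ell$ is an
injective immersion of a compact manifold. Hence every point of $Hx$ close
enough to $x$ has the form $\exp(X)x$, with $X\in\mathfrak m$ and
$|X|=O(|\exp(X)x-x|)$. We have
\[
\langle x,x\rangle=0,\qquad \langle x,Xx\rangle=0,\qquad
\langle x,X^2x\rangle=-\langle Xx,Xx\rangle=0,
\]
and so $\langle x,\exp(X)x\rangle=O(|X|^3)$.
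Put $y=\ell^{-k}x$. It follows that, for $k$ large and $\gamma\in H$,
\begin{equation}\label{phase}
\gamma y-y\in\Lambda\quad\Longrightarrow\quad
\langle y,\gamma y\rangle\in\Z_\ell .
\end{equation}
Define $f_k$ to be zero outside $Hy+\Lambda$, and put
\[
f_k(\gamma y+a)=\psi(\tfrac12\langle\gamma y,a\rangle)
\qquad(\gamma\in H,\ a\in\Lambda).
\]
If $\gamma y+a=\gamma'y+a'$, then
$\langle\gamma y,a\rangle-\langle\gamma'y,a'\rangle
\equiv\langle y,\gamma^{-1}\gamma'y\rangle$ modulo $\Z_\ell$.
So $f_k$ is well defined by \eqref{phase}, and it is a non-zero element of
$\Omega^H$. Its support consists of vectors of exact order $\ell^k$ modulo
$\Lambda$. Hence the $f_k$ are linearly independent.
\end{proof}

The next two lemmas show that most proper subalgebras are small.

\begin{lemma}\label{split}
If $g$ is prime and $\ell$ splits, then every proper subalgebra $\fh$ of
$\mathfrak{sl}(W)$ is small.
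\end{lemma}

\begin{proof}
If $W$ is reducible, take $x$ in a proper submodule. If $W$ is irreducible but
not absolutely irreducible, then the commutant of $\fh$ is a field $E$ of
degree $g$. In this case $\fh$ consists of elements of $E$ of trace zero, so
$\dim\fh<g$.

If $W$ is absolutely irreducible, then $\fh$ is semisimple. We use a theorem of
Gabber (\cite{Ka}, Theorem 1.6): in odd prime dimension, a proper irreducible
semisimple subalgebra of $\mathfrak{sl}_g$ is a form of $\mathfrak{sl}_2$, of
$\mathfrak{so}_g$, or, if $g=7$, of $\mathfrak g_2$. Each of these preserves a
non-degenerate symmetric form. Hence $\fh x\subset x^\perp$ for every $x$.
\end{proof}

\begin{lemma}\label{inert}
Let $g=3$ and let $\ell$ be inert. Let $\fh$ be a proper subalgebra of
$\su(V_\ell)$, normalized by a group $H$ of $F_\ell$-linear similitudes with
multipliers in $\Z_\ell^\times$. Then $\fh$ is small, or $H$ stabilizes an
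$F_\ell$-line.
\end{lemma}

\begin{proof}
Suppose first that $V_\ell$ is a reducible $\fh$-module over $F_\ell$. Passing
to an orthogonal complement if necessary, we find an $\fh$-stable line. If some
stable line is isotropic, then $\fh$ is small, so assume that none is.
Then the simultaneous eigenspaces of $\fh$ are anisotropic and their
eigenvalues have trace zero over $\Q_\ell$. Hence the eigenspaces are mutually
orthogonal, and none has dimension three. They are permuted by $H$, and their
dimensions are $(1)$, $(2,1)$ or $(1,1,1)$.

Thus $H$ stabilizes a line unless there are three eigenlines which it permutes
transitively. In that case, since the elements of $\Z_\ell^\times$ are norms,
the three lines have generators $e_1,e_2,e_3$ of equal length. For
$x=e_1+e_2+e_3$ we get $h(Xx,x)=h(e_1,e_1)\,\mathrm{tr}X=0$.

Suppose next that $V_\ell$ is irreducible but not absolutely irreducible. The
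commutant of $\fh$ is then a cubic extension $E$ of $F_\ell$. It contains $\fh$
and is stable under the adjoint involution, whose fixed field $E_0$ is cubic
over $\Q_\ell$. We can identify $V_\ell$ with $E$ so that
$h(x,y)=\mathrm{Tr}_{E/F_\ell}(ax\bar y)$ for some $a\in E_0^\times$.
The extension $E/E_0$ is unramified quadratic, and $\ell$ has odd valuation in
$E_0$. Hence there is an $x$ with $ax\bar x\in\{1,\ell\}$, and then
$h(Xx,x)=ax\bar x\,\mathrm{tr}X=0$.

Finally, suppose that $V_\ell$ is absolutely irreducible. Then $\fh$ is a form
of $\mathfrak{sl}_2$, and $V_\ell\simeq\fh\otimes F_\ell$ is its adjoint
representation. By Schur's lemma, $h$ is a multiple of the hermitian extension
of the Killing form. So any non-zero $x\in\fh$ satisfies $h([X,x],x)=0$ for all
$X\in\fh$.
\end{proof}

\section{The uniform open image conjecture}

We return to the notation of the Introduction. The group $\Pi_s$ makes sense
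for any closed point $s$ of $S$. We shall use the following known results.

\vspace{1mm}

\noindent
(i) (\cite{CT2}, Theorem 1.1) If $S$ is a curve and $d\ge1$, then there is an
integer $B$ such that $[\Pi:\Pi_s]\le B$ for all but finitely many closed
points $s$ of degree at most $d$.

\vspace{1mm}

\noindent
(ii) (\cite{Hu}) The set of closed points $s$ with $[\Pi:\Pi_s]=\infty$ does
not depend on $\ell$.

\vspace{1mm}

\noindent
(iii) (\cite{Se}, Section 10.6) The Frattini subgroup of a compact $\ell$-adic
Lie group is open.

\vspace{1mm}

\noindent
(iv) (\cite{Fa}) If a geometrically irreducible variety over a number field has
irregularity greater than its dimension, then its points over any number field
are not Zariski dense. This is Faltings' theorem on subvarieties of abelian
varieties, applied to the image of the Albanese map.

\vspace{1mm}

Let $\Pi(k)$ be the kernel of the action of $\Pi$ on $T_\ell/\ell^kT_\ell$.
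The following passage to the limit is a form of the argument with projective
systems of open subgroups in \cite{CT1}.

\begin{definition}
A sequence $(s_n)_{n\ge1}$ in $S(K)$ is {\it generic} if each proper closed
subset of $S$ contains $s_n$ for only finitely many $n$. We fix the
homomorphisms $\rho_{s_n}$ within their conjugacy classes. A closed subgroup
$H\subset\Pi$ is the {\it limit} of the sequence if
$\Pi_{s_n}\Pi(k)=H\Pi(k)$ whenever $n\ge k$.
\end{definition}

\noindent
Since the groups $\Pi/\Pi(k)$ are finite, every sequence has a subsequence with
a limit. The scheme $S$ has only countably many closed subsets. So, given
Zariski dense subsets $\Sigma_1\supset\Sigma_2\supset\cdots$ of $S(K)$, there is
a generic sequence with $s_n\in\Sigma_n$ which has a limit.

\begin{lemma}\label{limit}
Let $H$ be the limit of $(s_n)$.

\noindent
$(1)$ If $H\cap\bar\Pi$ is open in $\bar\Pi$, then $H$ is open in $\Pi$ and
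$\Pi_{s_n}=H$ for all large $n$.

\noindent
$(2)$ If each $\cA_{s_n}$ has a $G_K$-stable cyclic subgroup of order $\ell^n$,
then $H$ stabilizes a $\Q_\ell$-line in $T_\ell\otimes\Q_\ell$.
\end{lemma}

\begin{proof}
(1) The points $s_n$ are rational, so $\Pi_{s_n}\bar\Pi=\Pi$. By compactness
$H\bar\Pi=\Pi$, and hence $H$ is open. By (iii), some $\Pi(k)$ lies in the
Frattini subgroup of $H$. For $n\ge k$ we have $\Pi_{s_n}\Pi(k)=H$, which
forces $\Pi_{s_n}=H$.

(2) The $H$-stable points of $\mathbb P(T_\ell/\ell^kT_\ell)$ form a projective
system of non-empty finite sets.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{high}}

In this section we assume (Pic) and (Irr), and $\ell$ is a good prime.
The group $\Pi$ consists of $F$-linear similitudes of $V_\ell$ with multipliers
in $\Z_\ell^\times$. The group $\bar\Pi$ is the closure of the topological
monodromy group, so it lies in $L_\ell$. Its determinants lie in the finite
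group $\cO^\times$, so $\Lie(\bar\Pi)\subset\su(V_\ell)$.

\begin{lemma}\label{lift}
Assume {\rm (Dom)}. Let $(s_n)$ be a generic sequence, and let
$H_1\supset H_2\supset\cdots$ be open subgroups of $\Pi$ with intersection
$H'$. Suppose that for each $k$ there is a finite extension $K_k$ of $K$ such
that $\rho_{s_n}(G_{K_k})\subset H_k$ for all large $n$. Then
$\Lie(H'\cap\bar\Pi)$ is not small.
\end{lemma}

\begin{proof}
Assume that it is small. By Theorem \ref{forms}, there is an open subgroup
$J\subset L_\ell$ containing $H'\cap\bar\Pi$ with $q(L^\ell J)>\dim S$.
By compactness, $H_k\cap\bar\Pi\subset J$ for some $k$.

Let $S_k\to S$ be the connected finite \'etale cover attached to $H_k$. One
component of $S_k(\C)$ has its monodromy in $\Gamma=G(\Q)\cap L^\ell J$, so the
period map sends this component to $\Gamma\backslash\B$. The resulting map is
algebraic, by Borel's theorem \cite{Bo} applied to a finite cover of neat
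level. It is dominant by (Dom). Hence the irregularity of this component is at
least $q(L^\ell J)$, which exceeds $\dim S$. The geometric components of $S_k$
are conjugate over $K$, so they all have the same irregularity.

By (iv), $S_k(K_k)$ is not Zariski dense in any geometric component. But for
large $n$ the point $s_n$ lifts to $S_k(K_k)$. This contradicts the genericity
of $(s_n)$.
\end{proof}

Put $N=\#GL_{2g}(\Z/12\Z)$. By Raynaud's criterion, a $g$-dimensional abelian
variety $A$ over $K$ is semi-stable over $K(A[12])$. Consequently, if $t$ is
the image in $GL(T_\ell A)$ of an element of inertia at a finite place not
above $\ell$, then
\begin{equation}\label{unip}
(t^N-1)^2=0
\end{equation}
(\cite{Gr}, Propositions 3.5 and 4.7). In part (2) below we use this exponent
to remove the ramification of an abelian representation, as in \cite{Oz},
Section 4.

\begin{proposition}\label{key}
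Assume {\rm (Dom)}, and let $H$ be the limit of a generic sequence $(s_n)$.

\noindent
$(1)$ $\Lie(H\cap\bar\Pi)$ is not small.

\noindent
$(2)$ If $\ell$ is inert, then $H$ stabilizes no $F_\ell$-line in $V_\ell$.
\end{proposition}

\begin{proof}
For (1), apply Lemma \ref{lift} with $H_k=H\Pi(k)$ and $K_k=K$.

For (2), suppose that $H$ stabilizes $F_\ell e$, where $e\in T_\ell$ is
primitive. The group $H\Pi(k)$ acts on $e$ modulo $\ell^k$ through a character
\[
\theta_k\colon H\Pi(k)\to(\cO/\ell^k\cO)^\times .
\]
Put $H_k=\ker(\theta_k^N)$. These open subgroups form a decreasing sequence.
Their intersection $H'$ acts on $e$ by $N$-th roots of unity. Hence
$\Lie(H'\cap\bar\Pi)$ annihilates $e$, and in particular it is small.

Let $n\ge2k$, and let $t\in\Pi_{s_n}$ come from inertia at a finite place not
above $\ell$. By \eqref{unip}, we have $(\theta_{2k}(t)^N-1)^2=0$ in
$\cO/\ell^{2k}\cO$, and so $\theta_k(t)^N=1$. Thus, for fixed $k$, the
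characters $\theta_k^N\circ\rho_{s_n}$ with $n\ge 2k$ have bounded order and
are unramified at the finite places outside $\ell$. By the Hermite--Minkowski
theorem, they all become trivial over one finite extension $K_k$ of $K$.
The hypothesis of Lemma \ref{lift} is therefore satisfied, and we reach a
contradiction.
\end{proof}

\begin{proposition}\label{dominant}
Assume {\rm (Dom)}. Suppose that $g=3$, or that $g$ is prime and $\ell$ splits.
Then Conjecture \ref{UOI} is true.
\end{proposition}

\begin{proof}
Otherwise there is a generic sequence $(s_n)$ with $[\Pi:\Pi_{s_n}]>n$ which has
a limit $H$. Put $\fh=\Lie(H\cap\bar\Pi)$. It is normalized by $H$, because
$\bar\Pi$ is normal in $\Pi$. Proposition \ref{key}, combined with
Lemma \ref{split} or Lemma \ref{inert}, shows that $\fh=\su(V_\ell)$. Hence
$H\cap\bar\Pi$ is open in $\bar\Pi$. By Lemma \ref{limit} (1), the index
$[\Pi:\Pi_{s_n}]$ is finite and constant for large $n$, a contradiction.
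\end{proof}

\begin{proof}[Proof of Theorem \ref{high}]
The first assertion of (1) is contained in Proposition \ref{dominant}. Good
split primes exist, so the second assertion follows from (ii).

Suppose that (2) fails. By Lemma \ref{limit} (2), some generic sequence has a
limit $H$ which stabilizes a $\Q_\ell$-line. If $\ell$ is inert, the
$F_\ell$-span of this line contradicts Proposition \ref{key} (2). If $\ell$
splits, then $W$ or $W^\vee$ contains a line stable under $H\cap\bar\Pi$.
In either case $W$ is reducible under $\Lie(H\cap\bar\Pi)$, so this algebra is
small. This contradicts Proposition \ref{key} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The period map has generic rank $0$, $1$ or $2$. If the rank is $2$, then
Conjecture \ref{UOI} holds by Proposition \ref{dominant}. If the rank is $0$,
then $\bar\Pi$ is finite, and $[\Pi:\Pi_s]\le\#\bar\Pi$ for all $s\in S(K)$.

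Suppose that the rank is $1$. Let $S'\to S$ be a connected finite \'etale cover
trivializing $\cA[3]$, and let $d$ be its degree. The image of $S'$ in the fine
moduli scheme of polarized abelian threefolds with level $3$ structure has
dimension one. After shrinking $S$, we may therefore assume that $\cA_{S'}$ is
pulled back along a dominant morphism from $S'$ to a smooth connected curve
$C$. Let $\Pi_{S'}\subset\Pi_C$ be the corresponding monodromy groups.

Take $s\in S(K)$, a closed point $s'$ above $s$, and its image $c\in C$. Then
$c$ has degree at most $d$, and $[\Pi_c:\Pi_{s'}]\le d$. We apply (i) to $C$
over its field of constants. It gives an integer $B$ such that
\[
[\Pi:\Pi_s]\le d\,[\Pi_{S'}:\Pi_{s'}]\le d^2\,[\Pi_C:\Pi_c]\le d^2B,
\]
unless $c$ lies in a fixed finite set. The excluded points $s$ are not Zariski
dense. This proves Conjecture \ref{UOI} in all cases.

The group $\Pi$ is topologically finitely generated, so it has only finitely
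many closed subgroups of index at most a given bound. Thus only finitely many
groups $\Pi_s$ occur outside a proper closed subset of $S$. The rational points
of that subset lie on finitely many smooth, geometrically connected, locally
closed subvarieties of smaller dimension. On each of them, (Pic) and (Irr) hold
with the same $L$. The last assertion of the theorem follows by induction on
$\dim S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $M$ be the fine moduli scheme over $K$ of principally polarized threefolds
satisfying (Pic), together with a basis of the $3$-torsion. It is smooth and
quasi-projective. Embed $\Delta=GL_6(\Z/3\Z)$ in some $GL_m$ over $K$. The
universal family descends to $M'=(M\times GL_m)/\Delta$. By Hilbert's
Theorem 90, every such threefold over $K$ is the fiber at a point of $M'(K)$.

The character $\e_D$ of this family defines an \'etale double cover
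$M''\to M'$. The threefolds with $\e_{A,D}=1$ are fibers at points of $M''(K)$.
Let $S$ be one of the finitely many components of $M''$ which have a rational
point. Its monodromy lies in the kernel $L$ of $\e_D$ on the stabilizer in
$G(\A_f)$ of a self-dual lattice. Every $\ell\nmid2D$ is good for $L$.

For $D\equiv3\bmod8$, Dimitrov and Ramakrishnan attach to a canonical Hecke
character of $F$ a summand of $\cH$ which is unramified outside $D$. At each
$p\mid D$, this summand has a vector on which the stabilizer of the lattice
acts by the $p$-component of $\e_D$ (\cite{DR2}, Introduction and Section 1).
Hence $\cH^L\neq0$, and $q(L)>0$ by Proposition \ref{global}. The corollary now
follows from Theorem \ref{main}.
\end{proof}

\end{document}
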